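\documentclass[a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}

\title{Clustered coloring of graphs with no dominating $K_t$-model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A dominating $K_t$-model in a graph is a sequence of $t$ disjoint connected vertex sets in which every vertex of a later set has a neighbor in each earlier set. The Clustered Dominating Hadwiger Conjecture of Gir\~ao, Norin, Tamitegama and Tan asserts that graphs without such a model can be $(t-1)$-colored so that all monochromatic components have bounded size. We prove the conjecture in two settings:
\begin{itemize}
\item in every proper minor-closed class, and more generally in every subgraph-closed class of bounded expansion and asymptotic dimension at most $2$;
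\item in every class of bounded maximum degree.
\end{itemize}
In the first setting the number of colors is optimal. For the class of $K_t$-minor-free graphs the result is the Clustered Hadwiger Theorem of Dujmovi\'c, Esperet, Morin and Wood, of which we obtain a short new proof. Our bounds on the component size depend on the ambient class, so the conjecture for arbitrary graphs remains open.
\end{abstract}

\maketitle

\section{Introduction}
Graphs in this paper are finite and simple, and colorings need not be proper. A \emph{monochromatic component} of a coloring is a component of the subgraph induced by one color class. The coloring has \emph{clustering $c$} if no monochromatic component has more than $c$ vertices.

In 1943, Hadwiger~\cite{hadwiger} conjectured that every $K_t$-minor-free graph has a proper $(t-1)$-coloring. This holds for $t\le 6$~\cite{rst}, but it was recently disproved for large $t$~\cite{openai}; see~\cite{wood} for the known upper bounds. The number $t-1$ is nevertheless the right one if monochromatic components of bounded size are tolerated. Kawarabayashi and Mohar~\cite{km} showed that $O(t)$ colors then suffice, and Edwards, Kang, Kim, Oum and Seymour~\cite{edwards} showed that $t-2$ colors do not. Van den Heuvel and Wood~\cite{vdhw} reached $2t-2$ colors, and Dvo\v{r}\'ak and Norin~\cite{dn} reached $t-1$ colors for graphs of bounded treewidth and announced the general case. Dujmovi\'c, Esperet, Morin and Wood~\cite{demw} then proved the \emph{Clustered Hadwiger Theorem}: every $K_t$-minor-free graph is $(t-1)$-colorable with clustering bounded in terms of $t$.

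\subsection*{Dominating models}
A \emph{dominating $K_t$-model} in a graph $G$ is a sequence $(T_1,\ldots,T_t)$ of pairwise disjoint non-empty vertex sets, each inducing a connected subgraph, such that for $i<j$ every vertex of $T_j$ has a neighbor in $T_i$. Asking this of only one vertex of $T_j$ gives the usual description of a $K_t$-minor. The notion is due to Illingworth and Wood~\cite{iw}. Excluding a dominating $K_t$-model is much weaker than excluding a $K_t$-minor, and the property is not preserved by edge contractions. For instance, no graph of maximum degree at most $t-2$ has a dominating $K_t$-model.

Illingworth and Wood asked whether graphs with no dominating $K_t$-model are properly $(t-1)$-colorable. The answer is positive for $t\le 5$~\cite{iw,d4ct} and negative in general~\cite{is}. Gir\~ao, Norin, Tamitegama and Tan~\cite{gntt} proved that these graphs are properly $O(t\log^2t)$-colorable. They also proved that these graphs have $(t-1)$-colorings in which each color class induces a subgraph of bounded maximum degree, and they proposed the following strengthening.

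\begin{conjecture}[Clustered Dominating Hadwiger Conjecture~{\cite[Conjecture~27]{gntt}}]\label{conj}
For every $t$ there is a constant $c$ such that every graph with no dominating $K_t$-model is $(t-1)$-colorable with clustering $c$.
\end{conjecture}

Within a fixed proper minor-closed class, the closest earlier result is due to Liu and Wood~\cite{lw}. They showed that the graphs in such a class with no $K_{s,s'}$ subgraph are $(s+2)$-colorable with bounded clustering. As $K_{t-1,t}$ has a dominating $K_t$-model, this gives $t+1$ colors in the situation of Conjecture~\ref{conj}.

\subsection*{Our contribution}
Our main result confirms Conjecture~\ref{conj} in every proper minor-closed class. The excluded minor affects only the clustering, not the number of colors.

\begin{theorem}\label{thm:minor}
For every $t\ge 2$ and every graph $H$ there is a constant $c$ such that every $H$-minor-free graph with no dominating $K_t$-model is $(t-1)$-colorable with clustering $c$.
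\end{theorem}

The case $H=K_t$ is the Clustered Hadwiger Theorem. By the lower bound from~\cite{edwards}, the number of colors is optimal whenever $H$ has a $K_t$-minor. The proof uses only two properties of minor-closed classes, both defined at the end of this section.

\begin{theorem}\label{thm:main}
Let $\mathcal G$ be a subgraph-closed class of bounded expansion and asymptotic dimension at most $2$. For every $t\ge 2$ there is a constant $c$ such that every graph in $\mathcal G$ with no dominating $K_t$-model is $(t-1)$-colorable with clustering $c$.
\end{theorem}

For every $H$, the class of $H$-minor-free graphs has bounded expansion (see~\cite{scol}) and, by a theorem of Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott~\cite{asdim}, asymptotic dimension at most $2$. Hence Theorem~\ref{thm:main} implies Theorem~\ref{thm:minor}. These two facts are the only external results that we need. Theorem~\ref{thm:main} also applies to classes of bounded layered treewidth~\cite{asdim,dmw}, such as the graphs that can be drawn on a fixed surface with a bounded number of crossings per edge~\cite{dew}.

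Theorem~\ref{thm:main} does not cover expanders, which are a basic source of graphs with no dominating $K_t$-model. For bounded degree we use a different argument.

\begin{theorem}\label{thm:degree}
Let $t\ge 2$ and $\Delta\ge 1$. Every graph of maximum degree at most $\Delta$ with no dominating $K_t$-model is $(t-1)$-colorable with clustering $(5\Delta+4)^t$.
\end{theorem}

We do not prove Conjecture~\ref{conj} in full. That would require removing the dependence of the clustering on $H$ in Theorem~\ref{thm:minor}, or on $\Delta$ in Theorem~\ref{thm:degree}.

The coloring in Theorem~\ref{thm:main} is greedy. Each vertex must avoid the colors of at most $t-2$ selected earlier neighbors, its \emph{anchors}, and the remaining edges form a graph of bounded degree. In that graph we build one thick wall per color, which every large connected subgraph has to enter. A vertex in a wall takes the color of that wall only if it is forced to. A large monochromatic component therefore contains a long path of forced vertices, and we choose the anchors in advance so that no such path exists. This is possible because $t-1$ disjoint copies of such a path, attached to the same anchors, contain a dominating $K_t$-model.

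\subsection*{Organization of the paper}
Section~\ref{sec:models} describes the configurations that force a dominating model. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}. The proof of Theorem~\ref{thm:degree} is in Section~\ref{sec:degree} and can be read on its own.

\subsection*{Notation and terminology}
We write $[k]=\{1,\ldots,k\}$. A vertex set is \emph{connected} if it is non-empty and induces a connected subgraph. A set $T$ \emph{dominates} a set $Z$ disjoint from it if every vertex of $Z$ has a neighbor in $T$. A set $D$ is a \emph{dominating set} of $G$ if it dominates $V(G)\setminus D$. If every set of a dominating $K_s$-model dominates $Z$, then appending a dominating $K_{s'}$-model of $G[Z]$ gives a dominating $K_{s+s'}$-model. Every cycle $C$ has a dominating $K_3$-model, namely $(V(C)\setminus\{u,v\},\{u\},\{v\})$ for any edge $uv$ of $C$. In a graph of maximum degree at most $\Delta$, a ball of radius $r$ has at most $(\Delta+1)^r$ vertices.

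Let $<$ be a linear order of $V(G)$. For $x\in V(G)$, let $S_r(x)$ be the set of vertices $y\le x$ that are joined to $x$ by a path of length at most $r$ whose internal vertices are all larger than $x$. In particular, $x\in S_r(x)$. A class $\mathcal G$ has \emph{bounded expansion} if for every $r$ there is an integer $\sigma$ such that every $G\in\mathcal G$ has a linear order with $|S_r(x)|\le\sigma$ for all $x$. Zhu~\cite{zhu} showed that this agrees with the usual definition by shallow minors.

A class $\mathcal G$ has \emph{asymptotic dimension at most $2$} if there is a function $f:\mathbb N\to\mathbb N$ with the following property. For every $G\in\mathcal G$ and every $\rho\in\mathbb N$ there are three families $\mathcal U_1,\mathcal U_2,\mathcal U_3$ of vertex sets that together cover $V(G)$, such that distinct members of the same family are at distance more than $\rho$ in $G$, and any two vertices in the same member are at distance at most $f(\rho)$ in $G$.

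\section{Lemmas on dominating models}\label{sec:models}
In this section and the next, we fix an integer $k\ge 3$, which will be the number of colors, and we put $\ell:=10k$. We begin with three restrictions on common neighborhoods.

\begin{lemma}\label{lem:common}
Let $G$ be a graph with no dominating $K_{k+1}$-model, let $N\subseteq V(G)$, and let $Y$ be the set of vertices adjacent to every vertex of $N$.
\begin{enumerate}[(i)]
\item If $|N|=k-1$ and $T\subseteq V(G)\setminus N$ is connected, then at most $k$ vertices of $Y\setminus T$ have a neighbor in $T$.
\item If $|N|\ge k$, then $|Y|\le k$.
\item If $|N|=k-2$, then every $Y'\subseteq Y$ with $|Y\setminus Y'|\ge k-2$ induces a forest.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $N=\{x_1,x_2,\ldots\}$. For (i), suppose that $y_0,\ldots,y_k\in Y\setminus T$ are distinct and each has a neighbor in $T$. Then
$$\bigl(T\cup\{y_0\},\{x_1,y_1\},\ldots,\{x_{k-1},y_{k-1}\},\{y_k\}\bigr)$$
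is a dominating $K_{k+1}$-model. For (ii), apply (i) to $\{x_1,\ldots,x_{k-1}\}$ and $T=\{x_k\}$. For (iii), take distinct $y_1,\ldots,y_{k-2}\in Y\setminus Y'$. The sets $\{x_i,y_i\}$ form a dominating $K_{k-2}$-model, and each of them dominates $Y'$. A cycle in $G[Y']$ would supply three more sets.
\end{proof}

The next configuration is a path whose vertices each see $k-2$ prescribed classes of outside vertices, where the outside neighbors keep changing along the path.

\begin{definition}[Template]
A \emph{template} in $G$ is a sequence $(A_1,\ldots,A_\ell)$ of vertex sets such that
\begin{itemize}
\item $A_1\cup\dots\cup A_\ell$ can be partitioned into $k-2$ classes, each of which meets every $A_i$, and
\item $|A_i\cup A_{i+1}|\ge k-1$ for every $i<\ell$.
\end{itemize}
A path $v_1\ldots v_\ell$ \emph{fits} the template if it is disjoint from $A_1\cup\dots\cup A_\ell$ and, for every $i$, the vertex $v_i$ is adjacent to all vertices of $A_i$.
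\end{definition}

\begin{lemma}\label{lem:template}
If $k$ pairwise disjoint paths in $G$ fit the same template, then $G$ has a dominating $K_{k+1}$-model.
\end{lemma}
\begin{proof}
Let $(A_1,\ldots,A_\ell)$ be the template, let $X_1,\ldots,X_{k-2}$ be its classes, and let $P_j=v_1^j\ldots v_\ell^j$ for $j\in[k]$ be the paths. For each of the $5k$ odd indices $i<\ell$, some class contains at least two vertices of $A_i\cup A_{i+1}$. Hence one class does so for at least six odd indices. We may assume that this class is $X:=X_{k-2}$.

Form a word by listing the elements of $X\cap A_1$, then those of $X\cap A_2$, and so on. We say that the entries coming from $X\cap A_i$ have \emph{position} $i$. For each of the six odd indices $i$, the entries with position $i$ or $i+1$ are not all equal. These six blocks of entries are disjoint, so the word has a subsequence of length seven in which consecutive entries differ.

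We claim that the word has a subsequence $p,q,r,s$ with $\{p,s\}\cap\{q,r\}=\emptyset$. This is clear if the seven entries include four different vertices. Otherwise some vertex occurs three times among them. Take the first and third of these occurrences as $p$ and $s$, and take an entry different from $p$ in each of the two gaps as $q$ and $r$. This proves the claim.

Put $X'':=\{q,r\}$ and $X':=X\setminus X''$, so that $p,s\in X'$. Between the entries $p$ and $s$ of the word there are at least two entries from $X''$. Choose two of them, $x$ followed by $y$, with no entry from $X''$ between them. Let $a'\le a\le b\le b'$ be the positions of $p,x,y,s$, respectively. For $a<i<b$, the non-empty set $X\cap A_i$ is contained in $X'$. Define
\begin{align*}
T_h&:=X_h\cup V(P_h)\qquad\text{for }1\le h\le k-3,\\
T_{k-2}&:=X'\cup V(P_{k-2})\cup\bigl\{v_i^j : j\in\{k-1,k\},\ a'\le i<a\text{ or }b<i\le b'\bigr\},\\
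Z&:=X''\cup\bigl\{v_i^j : j\in\{k-1,k\},\ a\le i\le b\bigr\}.
\end{align*}
These sets are pairwise disjoint. Every vertex of every class has a neighbor on each path, and we have the edges $pv^j_{a'}$ and $sv^j_{b'}$. Thus $T_1,\ldots,T_{k-2}$ are connected.

For $h\le k-3$, the set $V(P_h)$ dominates all classes and $X_h$ dominates all paths. So $T_h$ dominates all later sets and $Z$. The set $T_{k-2}$ dominates $Z$ as well. Indeed, $V(P_{k-2})$ dominates $X''$. For $j\in\{k-1,k\}$, each $v_i^j$ with $a<i<b$ has a neighbor in $X'$. The vertex $v_a^j$ is adjacent to $p$ if $a'=a$, and to $v_{a-1}^j\in T_{k-2}$ otherwise. The argument for $v_b^j$ is symmetric.

Finally, $G[Z]$ contains a cycle. If $x=y$, then $a<b$, and $x$ forms a cycle with $v_a^k\ldots v_b^k$. If $x\ne y$, then the segments of $P_{k-1}$ and $P_k$ in $Z$ give two internally disjoint paths from $x$ to $y$. Appending a dominating $K_3$-model of this cycle to $(T_1,\ldots,T_{k-2})$ completes the proof.
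\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
We first select the anchors. Properties (A1) and (A2) below are a form of the sparsity argument behind the defective colorings in~\cite{edwards,oow}. Properties (A3) and (A4) will rule out long paths of forced vertices.

\begin{lemma}\label{lem:anchors}
For every $\sigma$ there is an integer $\Delta=\Delta(k,\sigma)$ with the following property. Let $G$ be a graph with no dominating $K_{k+1}$-model, and let $<$ be a linear order of $V(G)$ with $|S_{\ell+1}(x)|\le\sigma$ for all $x$. Then one can assign to each vertex $v$ a set $A(v)$ of neighbors of $v$, all smaller than $v$, such that the following hold. Here $F$ denotes the spanning subgraph of $G$ formed by the edges $xv$ with $x<v$ and $x\notin A(v)$.
\begin{itemize}
\item[(A1)] $|A(v)|\le k-1$ for every $v$.
\item[(A2)] $F$ has maximum degree at most $\Delta$.
\item[(A3)] For every set $N$ of size $k-2$, the set $\{v:A(v)=N\}$ induces a forest in $G$.
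\item[(A4)] There is no path $v_1\ldots v_\ell$ in $F$ such that $(A(v_1),\ldots,A(v_\ell))$ is a template, the path fits it, and the largest vertex of $A(v_1)\cup\dots\cup A(v_\ell)$ belongs to $A(v_1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $S(x):=S_{\ell+1}(x)$. If $v$ has at least $j\ge1$ neighbors smaller than itself, let $B_j(v)$ be the set of its $j$ smallest neighbors. If $x=\max B_j(v)$, then paths of length two through $v$ show that $B_j(v)\subseteq S(x)$. Consequently,
\begin{equation}\label{eq:few}
\text{each vertex is the maximum of at most $2^\sigma$ sets of the form $B_j(v)$.}
\end{equation}

For a non-empty set $N$, an \emph{$N$-path} is a path in $G$ that fits some template $(A_1,\ldots,A_\ell)$ with $A_1=N$ and $\max(A_1\cup\dots\cup A_\ell)=\max N$. Put $m:=\sigma+k\ell2^{\sigma\ell}$.

\smallskip
\noindent\emph{Step 1: For each $N$ there is a set $K(N)$ of at most $m$ vertices that meets all $N$-paths.}

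Let $x=\max N$. Consider an $N$-path $v_1\ldots v_\ell$ that avoids $S(x)$, together with a template as in the definition. All its vertices are larger than $x$. Otherwise, for the first $v_i<x$, the path $xv_1\ldots v_i$ would show that $v_i\in S(x)$. For each $i$ and each $y\in A_i\setminus\{x\}$, the path $xv_1\ldots v_iy$ now shows that $y\in S(x)$. So the template consists of subsets of $S(x)$.

There are at most $2^{\sigma\ell}$ such templates. For each of them choose a maximal family of pairwise disjoint paths that fit it. By Lemma~\ref{lem:template}, each family has fewer than $k$ members. Let $K(N)$ consist of $S(x)$ and the vertices of all chosen paths.

\smallskip
\noindent\emph{Step 2: If $|N|=k-1$, then at most $k\ell m$ vertices occur as the first vertex of an $N$-path.}

Let $Y$ be the set of vertices adjacent to all of $N$. Since $N$-paths avoid $N$, the first vertex of an $N$-path is a vertex of $Y$ at distance less than $\ell$ in $G-N$ from some $z\in K(N)\setminus N$. Fix $z$. For $i\ge1$, apply Lemma~\ref{lem:common}(i) to the ball of radius $i-1$ around $z$ in $G-N$. It shows that at most $k$ vertices of $Y$ are at distance exactly $i$ from $z$. So each $z$ accounts for at most $1+k(\ell-1)\le k\ell$ vertices.

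\smallskip
\noindent\emph{Step 3: Preliminary anchors.}

Call $v$ \emph{rich} if $B_{k-1}(v)$ is defined and $v$ is not the first vertex of a $B_{k-1}(v)$-path. If $v$ is rich, put $A'(v):=B_{k-1}(v)$. Otherwise put $A'(v):=B_{k-2}(v)$ if this is defined, and let $A'(v)$ be the set of all smaller neighbors of $v$ if it is not. Let $F'$ be the spanning subgraph formed by the edges $xv$ with $x<v$ and $x\notin A'(v)$.

We bound the degree of a vertex $x$ in $F'$. Its smaller neighbors lie in $S(x)$. If $v>x$ is a neighbor of $x$ in $F'$, then $x=\max B_j(v)$ for some $j\ge k-1$. Moreover, if $j=k-1$, then $v$ is not rich, so it is the first vertex of a $B_j(v)$-path. A given set $B_j(v)$ thus arises from at most $k\ell m$ such vertices $v$, by Step~2 if $j=k-1$ and by Lemma~\ref{lem:common}(ii) if $j\ge k$. By~\eqref{eq:few}, the maximum degree of $F'$ is at most
$$\Delta':=\sigma+2^\sigma k\ell m.$$

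\noindent\emph{Step 4: Final anchors.}

For a set $N$ of size $k-2$, let $V_N:=\{v:A'(v)=N\}$. Choose any $\min\{k-2,|V_N|\}$ vertices of $V_N$ and call them \emph{exceptional}. Also call $v\in V_N$ exceptional if its distance in $F'$ from $K(N)$ is less than $\ell$. Then $V_N$ has at most $m':=k+m(\Delta'+1)^\ell$ exceptional vertices. Put $A(v):=N\setminus\{\max N\}$ for each exceptional $v\in V_N$, and $A(v):=A'(v)$ for every vertex that is not exceptional.

Property (A1) is clear. Each edge of $F$ that is not in $F'$ joins an exceptional vertex of some $V_N$ to $\max N$. By~\eqref{eq:few}, property (A2) holds with $\Delta:=\Delta'+1+2^\sigma m'$.

If $|N|=k-2$, then $\{v:A(v)=N\}$ is the set of non-exceptional vertices of $V_N$. This set is empty or omits at least $k-2$ common neighbors of $N$. So (A3) follows from Lemma~\ref{lem:common}(iii).

Finally, suppose that $v_1\ldots v_\ell$ is a path as in (A4), and put $N:=A(v_1)$. Then it is an $N$-path. Each $A(v_i)$ has at least $k-2$ elements, so no $v_i$ is exceptional, and the path lies in $F'$. If $|N|=k-1$, then $v_1$ is rich and $N=B_{k-1}(v_1)$, contrary to the definition of a rich vertex. If $|N|=k-2$, then $v_1\in V_N$. Since the path meets $K(N)$, the vertex $v_1$ is exceptional, which is again a contradiction.
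\end{proof}

Next we construct the walls. The lemma is a variant of a standard device in dimension theory, which turns a cover by three families into a cover by many families in which each point is missed at most twice; see for example~\cite{bdlm}. The use of asymptotic dimension for clustered coloring of bounded-degree graphs appears in~\cite{asdim}.

\begin{lemma}\label{lem:walls}
Let $\mathcal G$ be a class of asymptotic dimension at most $2$, and let $p,\Delta\ge1$ be integers. There is a constant $c$ such that every $F\in\mathcal G$ of maximum degree at most $\Delta$ has vertex sets $W_1,\ldots,W_k$ with the following properties.
\begin{itemize}
\item[(W1)] Every path in $F$ on $p$ vertices meets at most two of $W_1,\ldots,W_k$.
\item[(W2)] For every $i\in[k]$, every connected subgraph of $F$ with more than $c$ vertices contains a path on $p$ vertices, all of which lie in $W_i$.
\end{itemize}
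\end{lemma}
\begin{proof}
Let $f$ be the function in the definition of asymptotic dimension. Put $\rho:=8pk$ and $c:=(\Delta+1)^{f(\rho)+\rho}$. Take families $\mathcal U_1,\mathcal U_2,\mathcal U_3$ for $F$ and $\rho$. Let $d_a(v)$ be the distance in $F$, possibly infinite, from $v$ to the union of $\mathcal U_a$. Define
$$W_i:=\bigl\{v:\ |d_1(v)-4pi|\le p\ \text{ or }\ |d_2(v)-4pi|\le p\bigr\}.$$
The intervals $[4pi-p,4pi+p]$ are pairwise at distance at least $2p$. Along a path on $p$ vertices, each of $d_1$ and $d_2$ therefore takes values in at most one of them. This proves (W1).

For (W2), let $Q$ be a connected subgraph with more than $c$ vertices, and put $\theta:=4pi$. Suppose first that some $v\in V(Q)$ has $d_1(v)=\theta$ or $d_2(v)=\theta$. As $|V(Q)|>(\Delta+1)^p$, there is a path in $Q$ on $p$ vertices starting at $v$. This path lies in $W_i$, as required.

Suppose now that there is no such vertex. Then each of $d_1$ and $d_2$ is either less than $\theta$ throughout $Q$ or greater than $\theta$ throughout $Q$. If both are greater, then $d_3=0$ throughout $Q$. In all cases there is an $a\in[3]$ such that each vertex of $Q$ is at distance less than $\theta$ from a member of $\mathcal U_a$. For adjacent vertices these members are at distance less than $2\theta\le\rho$, so they coincide. Hence a single member serves all of $Q$, and any two vertices of $Q$ are at distance at most $f(\rho)+\rho$ in $F$. This gives $|V(Q)|\le c$, a contradiction.
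\end{proof}

We can now color the graph.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A graph with no dominating $K_2$-model has no edges, and a graph with no dominating $K_3$-model is a forest. So we may assume that $k:=t-1\ge3$.

Let $G\in\mathcal G$ have no dominating $K_{k+1}$-model. Since $\mathcal G$ has bounded expansion, $V(G)$ has a linear order with $|S_{\ell+1}(x)|\le\sigma$ for all $x$, where $\sigma$ depends only on $\mathcal G$ and $k$. Let $\Delta$, the sets $A(v)$ and the graph $F$ be given by Lemma~\ref{lem:anchors}. As $\mathcal G$ is subgraph-closed, $F\in\mathcal G$. Apply Lemma~\ref{lem:walls} to $F$ with $p:=2\ell$ to obtain $c$ and $W_1,\ldots,W_k$. The constant $c$ depends only on $\mathcal G$ and $k$.

Write $W(v):=\{i:v\in W_i\}$. The forests in (A3) are pairwise disjoint, so there is a map $\pi:V(G)\to\{0,1\}$ that colors each of them properly.

We define $\varphi:V(G)\to[k]$ by going through the vertices in increasing order. When we reach $v$, its anchors have been colored, and $L(v):=[k]\setminus\varphi(A(v))$ is non-empty by (A1).
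\begin{itemize}
\item If $L(v)\not\subseteq W(v)$, let $\varphi(v)$ be any color in $L(v)\setminus W(v)$.
\item If $L(v)\subseteq W(v)$, let $\varphi(v):=\min L(v)$ if $\pi(v)=0$, and $\varphi(v):=\max L(v)$ if $\pi(v)=1$.
\end{itemize}
No vertex has the color of one of its anchors, so every monochromatic edge belongs to $F$.

Suppose that a monochromatic component of color $i$ has more than $c$ vertices. It is a connected subgraph of $F$, so by (W2) it contains a path $P$ on $2\ell$ vertices that lies in $W_i$. By (W1) there is a color $j\ne i$ with $W(v)\subseteq\{i,j\}$ for all $v\in V(P)$. Each $v\in V(P)$ has $\varphi(v)=i\in W(v)$, so it was colored by the second rule. Therefore
\begin{equation}\label{eq:forced}
i\in L(v)\subseteq\{i,j\}\qquad\text{for all }v\in V(P).
\end{equation}

Let $X:=\bigcup_{v\in V(P)}A(v)$. By~\eqref{eq:forced}, no vertex of $X$ has color $i$, so $X$ is disjoint from $P$. Also by~\eqref{eq:forced}, each of the $k-2$ colors other than $i$ and $j$ appears on $A(v)$ for every $v\in V(P)$. Partition $X$ into $k-2$ classes according to these colors, adding any vertices of color $j$ to the first class. Then every class meets $A(v)$ for every $v\in V(P)$.

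We claim that $|A(u)\cup A(v)|\ge k-1$ for every edge $uv$ of $P$. Otherwise $A(u)$ and $A(v)$ are the same set of size $k-2$. Then $L(u)=L(v)=\{i,j\}$ and $\pi(u)\ne\pi(v)$, so the second rule gives $u$ and $v$ different colors. This is impossible, and the claim follows.

Now choose $v_1\in V(P)$ with $\max X\in A(v_1)$. Since $P$ has $2\ell$ vertices, it has a subpath $v_1\ldots v_\ell$ starting at $v_1$. By the last two paragraphs, $(A(v_1),\ldots,A(v_\ell))$ is a template and this subpath fits it. This contradicts (A4). Hence $\varphi$ has clustering $c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:degree}}\label{sec:degree}
In this section $k$ is any positive integer. We first show that a graph with no clustered $k$-coloring has an induced subgraph with $k$ almost disjoint dominating sets, all of whose components are large. The proof adapts the alternating-tree argument of Haxell~\cite{haxell}. For related results on partitions with bounded components, see Haxell, Szab\'o and Tardos~\cite{hst}.

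\begin{lemma}\label{lem:haxell}
Let $k,c\ge1$ be integers, and let $G$ be a graph that is not $k$-colorable with clustering $c$. Then there are a non-empty set $W\subseteq V(G)$ and dominating sets $D_1,\ldots,D_k$ of $G[W]$ such that
\begin{itemize}
\item every component of each $G[D_j]$ has more than $c$ vertices, and
\item at most $|W|/c$ vertices belong to more than one of the sets $D_j$.
\end{itemize}
\end{lemma}
\begin{proof}
By passing to an induced subgraph, we may assume that $G-v_0$ is $k$-colorable with clustering $c$ for some vertex $v_0$. Let $\varphi$ be such a coloring. A \emph{move} is a pair $(u,j)\in V(G)\times[k]$ such that $u$ does not have color $j$. Let $Q(u,j)$ be the union of the vertex sets of the monochromatic components of color $j$ that contain a neighbor of $u$. The move is \emph{blocked} if $|Q(u,j)|\ge c$. If it is not blocked, then giving $u$ the color $j$ preserves clustering $c$.

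A \emph{chain} for $\varphi$ is a possibly empty sequence of moves $(u_1,j_1),\ldots,(u_n,j_n)$ that satisfies the following conditions, where $Q_i:=Q(u_i,j_i)$.
\begin{enumerate}[(a)]
\item All moves, except possibly the last, are blocked.
\item $u_i\in\{v_0\}\cup Q_1\cup\dots\cup Q_{i-1}$ for every $i$.
\item If $h<i$ and $j_h=j_i$, then $u_i$ neither lies in nor has a neighbor in $Q_h\cup\{u_h\}$.
\end{enumerate}
By (c), the sets $Q_i$ are pairwise disjoint. Together with (a), this shows that there are only finitely many chains. Choose $\varphi$ and a chain for it so that the sequence $(|Q_1|,\ldots,|Q_n|,\infty)$ is lexicographically smallest.

We claim that all moves of this chain are blocked. Suppose that the last one is not, and give $u_n$ the color $j_n$. Since $G$ has no $k$-coloring with clustering $c$, we have $u_n\ne v_0$. So $u_n\in Q_i$ for a unique $i<n$, and by (b) the vertex $u_n$ differs from $u_1,\ldots,u_i$.

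Consider the effect of the recoloring on $Q_h$ for $h\le i$. Adding $u_n$ to the color class $j_n$ changes none of these sets, by (c). Removing $u_n$ from the color class $j_i$ affects only its old component, which lies in $Q_i$. Thus $Q_1,\ldots,Q_{i-1}$ are unchanged and $Q_i$ becomes smaller. The first $i$ moves form a chain for the new coloring, and this chain contradicts our choice. The claim follows.

Put
$$W:=\{v_0\}\cup Q_1\cup\dots\cup Q_n\qquad\text{and}\qquad D_j:=\bigcup_{i:\,j_i=j}\bigl(Q_i\cup\{u_i\}\bigr).$$
By (b), $D_j\subseteq W$. Every vertex of $W$ of color $j$ lies in $D_j$. If some $u\in W\setminus D_j$ had no neighbor in $D_j$, we could append the move $(u,j)$ to the chain and obtain a lexicographically smaller sequence. So $D_j$ is a dominating set of $G[W]$.

Each set $Q_i\cup\{u_i\}$ is connected and has more than $c$ vertices, which gives the first item. A vertex in two of the sets $D_j$ must be one of $u_1,\ldots,u_n$, and $n\le|W|/c$. This gives the second item.
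\end{proof}

It remains to make these dominating sets connected, one after another. We use an observation that goes back to Duchet and Meyniel~\cite{dm}. If a dominating set of a connected graph induces a disconnected subgraph, then two of its components are at distance at most three. So the number of components can be reduced by adding at most two vertices.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Put $k:=t-1$, $\lambda:=5\Delta+4$ and $c:=\lambda^{k+1}$. Let $G$ have maximum degree at most $\Delta$, and suppose that it is not $k$-colorable with clustering $c$. We find a dominating $K_{k+1}$-model. Take $W,D_1,\ldots,D_k$ from Lemma~\ref{lem:haxell}, and write $w:=|W|$.

We construct sets $W=U_0\supseteq U_1\supseteq\dots\supseteq U_{k-1}$ with the following properties.
\begin{enumerate}[(i)]
\item For every component $C$ of $G[U_j]$ there is a dominating $K_j$-model in $G$ all of whose sets dominate $V(C)$.
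\item $|D_i\setminus U_j|\le\lambda^jw/c$ for every $i>j$.
\end{enumerate}
Both hold for $j=0$, with the empty model. Let $1\le j\le k-1$, suppose that $U_{j-1}$ has been constructed, and put $b:=\lambda^{j-1}w/c$.

The graph $G[D_j]$ has at most $w/c\le b$ components. The set $D:=D_j\cap U_{j-1}$ arises from $D_j$ by deleting at most $b$ vertices, so $G[D]$ has at most $(\Delta+1)b$ components. Let $E$ be the set of vertices of $U_{j-1}\setminus D$ with no neighbor in $D$. Each of them has a neighbor in $D_j\setminus U_{j-1}$, so $|E|\le\Delta b$.

Now $D\cup E$ is a dominating set of $G[U_{j-1}]$ that induces at most $(2\Delta+1)b$ components. By the observation above, we can add at most $2(2\Delta+1)b$ vertices to it and obtain a set $T\subseteq U_{j-1}$ that meets each component of $G[U_{j-1}]$ in a connected dominating set of that component. Put $U_j:=U_{j-1}\setminus T$.

Each component $C'$ of $G[U_j]$ lies in a component $C$ of $G[U_{j-1}]$. Appending $T\cap V(C)$ to the model for $C$ proves (i) for $C'$. For $i>j$ we have $|D_i\cap D|\le w/c\le b$, and hence
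$$|D_i\setminus U_j|\le|D_i\setminus U_{j-1}|+|D_i\cap D|+|T\setminus D|\le b+b+\Delta b+2(2\Delta+1)b=\lambda b.$$
This proves (ii) and completes the construction.

Since $D_k$ is a dominating set of $G[W]$, we have $|D_k|\ge w/(\Delta+1)$. By (ii), the number of vertices that lie in or have a neighbor in $D_k\setminus U_{k-1}$ is at most
$$(\Delta+1)\lambda^{k-1}\frac wc=\frac{(\Delta+1)w}{\lambda^2}<\frac{w}{\Delta+1}.$$
So some $u\in D_k$ is not among them. The component of $G[D_k]$ containing $u$ has more than one vertex, so $u$ has a neighbor $v\in D_k$. Then $u$ and $v$ lie in the same component of $G[U_{k-1}]$. Appending $\{u\}$ and $\{v\}$ to the model that (i) provides for this component gives a dominating $K_{k+1}$-model.
\end{proof}

\end{document}
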